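\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ep}{\epsilon}
\newcommand{\pf}{\textbf{Proof}\par}
\newcommand{\qed}{\hfill$\Box$\par}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\Large\textbf{THE CRITICAL ADIABATIC EXPONENT FOR RIGID BODIES IN A COMPRESSIBLE ELECTRICALLY CONDUCTING FLUID}\\[8mm]
\Large\textbf{Abstract}
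\end{center}
We study finitely many insulating rigid bodies in a viscous, compressible, electrically conducting fluid with pressure $a\rho^\gamma$. Weak solutions were known to exist for $\gamma>\frac32$. We prove that they exist for all data of finite energy, and satisfy the energy inequality, whenever $\gamma>\frac98$. We also show that $\frac98$ is the exact threshold for the compactness behind this result: for $1<\gamma<\frac98$, every smooth kinematically admissible motion is a limit of weak solutions with uniformly bounded energy. In particular, for smooth data, weak solutions of bounded energy exist in that range as well. The first result rests on an interior estimate for the momentum, the second on convex integration with a hierarchy of small, dense particles.

\section{Introduction}

This article concerns the range of adiabatic exponents $\gamma$ for which the motion of insulating rigid bodies in a conducting compressible fluid can be described by global weak solutions. The problem combines fluid-structure interaction with magnetohydrodynamics. Without electromagnetic fields it was solved by Feireisl \cite{F}, and for an incompressible conducting fluid it was treated in \cite{BNSS}. Scherz \cite{S} proved global existence for the full system, whose derivation is given in \cite{SS}. Both \cite{F} and \cite{S} require $\gamma>\frac32$, which excludes for instance the diatomic value $\frac75$.

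This restriction is inherited from the theory of Lions \cite{L} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for the Navier-Stokes equations alone. For those equations it has recently been lowered. Hong, Peng and Zhu \cite{HPZ} reach $\gamma>\frac43$ on the torus and state an extension to bounded domains. Liu and Zhang \cite{LZ} reach $\gamma>\frac98$ on $\R^3$.

Our first result extends the theorem of \cite{S} to $\gamma>\frac98$. The exponent and the strategy are those of \cite{LZ}: a projected form of Serre's determinant inequality \cite{Se} bounds the momentum in $L^2H^{-s}$ with $s<1$, and this bound yields compactness. We give a self-contained version which is local in space and time and admits any integrable force. It therefore applies in a bounded domain, in the presence of the Lorentz force, and regardless of contacts between the bodies.

One would like to continue this argument down to $\gamma>1$. Our second result, which is the main novelty of the article, shows that the compactness theorem is false for every $\gamma\in(1,\frac98)$. In this range we construct weak solutions with a renormalized density, bounded energy and a velocity in $C([0,T];H^1_0)$ near any smooth motion, whether or not that motion obeys the momentum equation. The missing force is supplied by small, dense and very fast particles of fluid. The main difficulty is to confine them against their own pressure at all times. We do this by means of the inertia of heavier particles arranged in nested cells.

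The iteration follows the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}. Concentrated densities carried by Sobolev fields come from \cite{MS,BCD}, and the use of a time derivative to absorb oscillating stresses from \cite{BV}. The timing of the cells is modelled on Whitney's function \cite{W}. Convex integration with positive definite stresses is also used in the preprint \cite{N} to obtain non-uniqueness for the compressible Navier-Stokes equations, and we claim no priority for non-uniqueness itself.

The solutions for $\gamma<\frac98$ require smooth data and need not satisfy the energy inequality. Existence with that inequality for $\gamma\le\frac98$ remains open, and we prove nothing at $\gamma=\frac98$.

The results are stated in Section \ref{s2}. The case $\gamma>\frac98$ occupies Sections \ref{s3}--\ref{s5} and the case $\gamma<\frac98$ Sections \ref{s6} and \ref{s7}. Three auxiliary lemmas are proved in the appendix.

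\subsection{Model}

We use the model of \cite{S}. Let $\Omega\subset\R^3$ be a bounded domain and $Q=(0,T)\times\Omega$. At time $t$ the bodies occupy $S(t)=\bigcup_{i=1}^mS^i(t)$ and the fluid occupies $F(t)=\Omega\setminus\overline{S(t)}$. The corresponding parts of $Q$ are $Q^s$ and $Q^f$.

\subsection{Mechanical subsystem}

In $Q^f$ the density $\rho$, the velocity $u$ and the magnetic induction $B$ satisfy
\[
\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=\dv\T(u)+\rho g+\tfrac1\mu\curl B\times B .
\]
Here $p=a\rho^\gamma$, $\T(u)=2\nu\D(u)+\lambda\dv u\,\Id$, and $\D$ is the symmetric gradient. The bodies obey Newton's laws under the force $\rho g$ and the traction $(\T-p\Id)\mathrm n$. The velocity is continuous across $\partial S(t)$ and vanishes on $\partial\Omega$.

\subsection{Electromagnetic subsystem}

With the electric field $E$ and a given current $J$, we have $\partial_tB+\curl E=0$ and $\dv B=0$ in $Q$, and
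\[
\tfrac1\mu\curl B=\sigma(E+u\times B)+J\ \text{ in }Q^f,\qquad \curl B=0,\quad \dv E=0\ \text{ in }Q^s .
\]
The fields $B$ and $E\times\mathrm n$ do not jump across $\partial S(t)$, while $B\cdot\mathrm n$ and $E\times\mathrm n$ vanish on $\partial\Omega$.

\section{Variational formulation and main results}\label{s2}

\subsection{Notation}

As in \cite{S} (see also \cite[Theorem 7.1]{SS}), $\Omega$ is simply connected and of class $C^{2,\xi}$, and the initial bodies $S_0^i\subset\Omega$ are $C^2$ domains with disjoint closures and union $S_0$. We assume $a,\nu,\sigma,\mu>0$, $\nu+\lambda\ge0$ and $g,J\in L^\infty(Q)$.

The bodies are $S^i(t)=X^i(t;S^i_0)$ with isometries $X^i(t;\cdot)$. A velocity $u$ is \emph{compatible} with $X=(X^i)$ if it agrees on $S^i(t)$ with a rigid velocity field whose flow is $X^i$. The space $T(S)$ consists of all $\phi\in\mathcal D(Q)$ with $\D(\phi)=0$ near $\overline{Q^s}$, and $Y(S)$ of all $b\in\mathcal D(Q)$ with $\curl b=0$ near $\overline{Q^s}$.

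We write $L^2H^1$ for $L^2(0,T;H^1)$, and so on. We fix the mollifier $\omega(y)=c\exp(-1/(1-|y|^2))$ on the unit ball $U$ and put $\omega_r=r^{-3}\omega(\cdot/r)$. A smooth field $\psi$ is \emph{monotone} if $\D(\psi)\ge0$.

\subsection{Weak solutions}

The initial data satisfy
\begin{equation}\label{data}
0\le\rho_0\in L^\gamma,\quad \frac{|(\rho u)_0|^2}{\rho_0}\in L^1,\quad (\rho u)_0=0\text{ on }\{\rho_0=0\},\quad B_0\in L^2,\quad\dv B_0=0,\quad B_0\cdot\mathrm n=0 .
\end{equation}

\begin{definition}\label{def}
A weak solution consists of a motion $X$, a compatible velocity $u\in L^2H^1_0$, a density $0\le\rho\in L^\infty L^\gamma\cap C([0,T];L^1)$ with $\rho|u|^2\in L^\infty L^1$, and a field $B\in L^\infty L^2\cap L^2H^1$ with
\begin{equation}\label{Bcon}
\dv B=0,\qquad B\cdot\mathrm n|_{\partial\Omega}=0,\qquad\curl B=0\text{ in }Q^s,
\end{equation}
which have the following properties. Extended by zero, $\rho$ and $u$ satisfy in $\mathcal D'((0,T)\times\R^3)$
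\begin{equation}\label{ren}
\partial_t\zeta(\rho)+\dv(\zeta(\rho)u)=(\zeta(\rho)-\rho\zeta'(\rho))\dv u
\end{equation}
for $\zeta(z)=z$ and for all $\zeta\in C^1([0,\infty))$ with $|\zeta'(z)|\le Cz^{\gamma/2-1}$ on $[1,\infty)$. For $\phi\in T(S)$ and $b\in Y(S)$,
\begin{align}
\int_Q\rho u\cdot\partial_t\phi+(\rho u\otimes u+p\Id-\T(u)):\D(\phi)+\Big(\rho g+\frac1\mu\curl B\times B\Big)\cdot\phi&=0,\label{mom}\\
\int_QB\cdot\partial_tb+\Big(u\times B+\frac1\sigma J-\frac1{\sigma\mu}\curl B\Big)\cdot\curl b&=0.\label{ind}
\end{align}
Finally $\rho(0)=\rho_0$, and $\rho u$ and $B$ attain their initial values when tested with fields in $\mathcal D(\Omega)$ which are rigid, respectively curl-free, near $\overline{S_0}$.
\end{definition}

This is \cite[Definition 2.1]{S}, with the bound on the kinetic energy and the admissible growth of $\zeta$ made explicit. By dominated convergence it suffices to verify \eqref{ren} for $\zeta(z)=z$ and for compactly supported $\zeta'$.

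\subsection{Main results}

\begin{theorem}\label{A}
Let $\gamma>\frac98$. For all data \eqref{data} there is a weak solution which satisfies, for almost all $t$,
\begin{align}
&\int_\Omega\Big(\frac{\rho|u|^2}2+\frac{a\rho^\gamma}{\gamma-1}+\frac{|B|^2}{2\mu}\Big)(t)+\int_0^t\!\!\int_\Omega\T(u):\D(u)+\frac{|\curl B|^2}{\sigma\mu^2}\nonumber\\
&\qquad\le\int_\Omega\frac{|(\rho u)_0|^2}{2\rho_0}+\frac{a\rho_0^\gamma}{\gamma-1}+\frac{|B_0|^2}{2\mu}+\int_0^t\!\!\int_\Omega\rho g\cdot u+\frac{J\cdot\curl B}{\sigma\mu}.\label{en}
\end{align}
\end{theorem}

Theorem \ref{A} follows from a compactness statement, in which $\alpha_n=0$ is allowed.

\begin{theorem}\label{B}
Let $\gamma>\frac98$, $\beta>1$ and $0\le\alpha_n\to0$. Let $(X_n,\rho_n,u_n,B_n)$ be weak solutions for the pressures $p_n=a\rho_n^\gamma+\alpha_n\rho_n^\beta$. Assume that their initial data converge in $L^\gamma\times L^1\times L^2$ to data \eqref{data}, and that
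\begin{equation}\label{bd}
\big\|\rho_n|u_n|^2+p_n+|B_n|^2\big\|_{L^\infty L^1}+\|u_n\|_{L^2H^1}+\|B_n\|_{L^2H^1}\le C .
\end{equation}
Then, along a subsequence, $X_n\to X$ locally uniformly, $\rho_n\to\rho$ in $L^1(Q)$ and $(u_n,B_n)\rightharpoonup(u,B)$ in $L^2H^1$, and the limit is a weak solution for the pressure $a\rho^\gamma$.
\end{theorem}

We call $(X,\rho,u)$ a \emph{smooth motion} if $\rho>0$ and $u$ are smooth on $\overline Q$, solve the continuity equation, and $u$ vanishes on $\partial\Omega$ and is compatible with $X$. The momentum equation is not required.

\begin{theorem}\label{C}
Let $1<\gamma<\frac98$, $g\in C(\overline Q)$ and $J\in L^2H^1_0$. Let $B_0\in H^1(\Omega)$ satisfy \eqref{data} and be curl-free in $S_0$. For every smooth motion $(X,\bar\rho,\bar u)$ there is a constant $C$ with the following property. For every $\delta>0$ there is a weak solution $(X,\rho,u,B)$ with the data $\bar\rho(0)$, $\bar\rho\bar u(0)$, $B_0$ such that
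\[
\|\rho-\bar\rho\|_{C([0,T];L^\gamma)}+\|u-\bar u\|_{C([0,T];H^1)}\le\delta,\qquad
\big\|\rho|u|^2\big\|_{L^\infty L^1}+\|B\|_{C([0,T];H^1)}\le C .
\]
\end{theorem}

This has two consequences. First, take $g=J=B_0=\bar u=0$ and a time-independent $\bar\rho$ whose gradient does not vanish identically in the fluid. This is not a solution. Hence \emph{Theorem \ref{B} fails for every $\gamma\in(1,\frac98)$}, even for $\alpha_n=0$ and fixed smooth data.

Second, for $g,J,B_0$ as in Theorem \ref{C}, weak solutions exist whenever $\overline{S_0}\subset\Omega$, $\rho_0>0$ is smooth and $u_0$ is smooth, rigid on each body and zero on $\partial\Omega$. Indeed, write $u_0=u_1+u_2$, where $u_1\in\mathcal D(\Omega)$ is rigid near each $\overline{S_0^i}$ and $u_2=0$ on $S_0$. Let $\vartheta$ be a cut-off supported close to $t=0$ with $\vartheta(0)=1$, and let $\Phi_t$ be the flow of $\vartheta u_1$. Then $\vartheta(u_1+u_2\circ\Phi_t^{-1})$ generates a smooth motion with these data.

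\section{Approximate system}\label{s3}

We start from the last approximation level of \cite{S}.

\begin{proposition}[{\cite[Sections 3--8]{S}}]\label{app}
Let $\gamma>1$, $\alpha>0$, and let $\beta>\max\{4,\gamma\}$ be sufficiently large. In addition to \eqref{data}, let $\rho_0\in C^{2,1/2}(\overline\Omega)$, $\alpha\le\rho_0\le\alpha^{-1/(2\beta)}$, $\nabla\rho_0\cdot\mathrm n=0$, $(\rho u)_0\in C^2(\overline\Omega)$ and $B_0\in H^2$. Then there is a weak solution for the pressure $a\rho^\gamma+\alpha\rho^\beta$. It satisfies \eqref{en} with $\frac\alpha{\beta-1}\rho^\beta$ added to the energy density on both sides.
\end{proposition}

The condition $\gamma>\frac32$ is a standing assumption in \cite{S}, but it is first used in Section 9 there. Before that, all integrability of the density comes from $\alpha\rho^\beta$. The term $a\rho^\gamma$ enters only as an increasing pressure of lower order with a convex potential.

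\section{Interior estimate for the momentum}\label{s4}

By a cylinder we mean the product of an interval and a ball. The following is a local form of the estimate of Liu and Zhang \cite{LZ}. Note that $\frac{11}{8\gamma+2}<1$ exactly when $\gamma>\frac98$.

\begin{proposition}\label{key}
Let $Q_1\Subset Q_2$ be cylinders. Suppose that $\rho\ge0$, $p\ge a\rho^\gamma$ and
\[
\partial_t\rho+\dv(\rho u)=0,\qquad\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=\dv\T+f\quad\text{in }\mathcal D'(Q_2),
\]
where $\|\rho|u|^2+p\|_{L^\infty L^1}+\|\T\|_{L^2}+\|f\|_{L^1}\le E_0$ on $Q_2$. Then, for $\frac{11}{8\gamma+2}<s<1$ and $\varphi\in\mathcal D(Q_1)$,
\[
\|\varphi\rho u\|_{L^2H^{-s}(\R^3)}\le C(E_0,a,\gamma,s,\varphi,Q_1,Q_2).
\]
\end{proposition}

\pf
Choose a cylinder $Q'$ with $Q_1\Subset Q'\Subset Q_2$ and $0\le\chi\in\mathcal D(Q_2)$ equal to $1$ near $\overline{Q'}$. A subscript $r$ denotes convolution with $\omega_r$, where $r$ is small.

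\emph{Step 1: integration along lines.} For $v\in U$ put
\[
A^v(y)=\int\big[\chi\big(\rho(u-v)\otimes(u-v)+p\Id\big)\big](t,y+tv)\,dt,\qquad \T^v(y)=\int[\chi\T](t,y+tv)\,dt .
\]
The equations give
\[
(\partial_t+v\cdot\nabla)(\rho(u-v))+\dv\big(\rho(u-v)\otimes(u-v)+p\Id-\T\big)=f .
\]
Multiplying by $\chi$ and integrating along lines, we find $\|\dv(A^v-\T^v)\|_{L^1}\le C$. The Fourier transform of $\T^v$ at $\xi$ is the space-time transform of $\chi\T$ at $(-v\cdot\xi,\xi)$. Integrating first in the component of $v$ parallel to $\xi$, we obtain the velocity averaging bound
\begin{equation}\label{av}
\int_U\|\T^v\|_{H^{1/2}}^2\,dv\le C .
\end{equation}

\emph{Step 2: the determinant.} We follow \cite{Se}. Let $A=A^v_{2r}\ge0$ and $h=(\det A)^{1/2}$, and assume $\int h>0$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{V}, there is a convex $\theta$ with $|\nabla\theta|\le1$ whose pointwise Hessian has determinant $|U|h/\int h$ a.e.\ on $\{h>0\}$. The singular part of the Hessian is nonnegative. The inequality of arithmetic and geometric means therefore gives
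\[
c\Big(\int h\Big)^{2/3}\le\int A:\nabla^2\theta\le C+\Big|\int\dv\T^v_{2r}\cdot\nabla\theta\Big| .
\]
On bounded sets $\nabla\theta$ is bounded in $BV\cap L^\infty$, hence in $H^{1/2-\delta}$ for each small $\delta>0$. So the last term is at most $C_\delta r^{-\delta}\|\T^v\|_{H^{1/2}}$. Put
\[
P=\int(\chi p)_{2r}(t,y+tv)\,dt,\qquad K=P+\int(\chi\rho|u-v|^2)_{2r}(t,y+tv)\,dt .
\]
Then $\det A\ge P^2K$, and \eqref{av} yields, for every $\delta>0$,
\begin{equation}\label{det}
\int_U\int_{\R^3}PK^{1/2}\,dy\,dv\le C_\delta r^{-\delta}.
\end{equation}

\emph{Step 3: one line.} Let $\Lambda=r^{-11/(4\gamma+1)}$ and $z(t)=\rho_r(t,y+tv)$. Let $I(y,v)$ be the integral of $\rho_r(\rho|u|^2)_r$ over those $t$ for which $(t,y+tv)\in Q_1$ and $z(t)>\Lambda$. In $Q'$ we have $z^\gamma\le Cp_{2r}$ by Jensen's inequality, and $(\rho|u|^2)_r\le Cr^{-3}$. Hence
\begin{equation}\label{I1}
I\le Cr^{-3}\Lambda^{1-\gamma}P .
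\end{equation}
Suppose $I>0$. Then the line stays in $Q'$ during an interval of length at least $c$, on which $Z:=\sup z>\Lambda$. The continuity equation and $r^2|\nabla\omega_r|^2\le C\omega_r\omega_{2r}$ give
\[
|z'|\le Cr^{-1}z^{1/2}(\rho|u-v|^2)_{2r}^{1/2}.
\]
We bound $z^{(\gamma+1)/2}$ by its mean plus its variation:
\[
Z^{(\gamma+1)/2}\le1+CP+Cr^{-1}(PK)^{1/2}.
\]
Since $Z$ is large and $P\le K$, this implies $Z\le C\Lambda^{-\gamma}r^{-2}PK$. Where $z\ge1$ we have $(\rho|u|^2)_r\le C(\rho|u-v|^2+p)_{2r}$. Thus
\begin{equation}\label{I2}
I\le CZK\le C\Lambda^{-\gamma}r^{-2}PK^2 .
\end{equation}
The geometric mean of \eqref{I1} and \eqref{I2} with weights $\frac34$ and $\frac14$ gives
\[
I\le Cr^{-11/4}\Lambda^{3/4-\gamma}PK^{1/2}=C\Lambda PK^{1/2}.
\]

\emph{Step 4: conclusion.} Treating $\{\rho_r\le\Lambda\}$ by the energy bound and using \eqref{det}, we get
\[
\int_{Q_1}(\rho|u|)_r^2\le\int_{Q_1}\rho_r(\rho|u|^2)_r\le C\Lambda+C\int_U\int I\,dy\,dv\le C_\delta r^{-\frac{11}{4\gamma+1}-\delta}.
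\]
The Bessel kernel of order $s$ is bounded by $C\sum_{i\ge i_0}2^{-is}\omega_{2^{-i}}$ plus a function in $L^2$. Summation over $r=2^{-i}$ proves the claim.\qed

\section{Limit passage in the artificial pressure}\label{s5}

We prove Theorem \ref{B}. Bars denote weak limits along a subsequence. We may assume that $(u_n,B_n)\rightharpoonup(u,B)$ in $L^2H^1$ and $\rho_n\to\rho$ in $C_{\rm weak}([0,T];L^\gamma)$.

\subsection{Rigid bodies and induction equation}

The following facts are proved in \cite[Corollary 10.1, Section 6.2]{S} from the bounds on $u_n$ and $B_n$ alone. The motions $X_n$ converge locally uniformly to a motion $X$ compatible with $u$, so each element of $T(S)$ or $Y(S)$ is an admissible test function for large $n$. The field $B$ satisfies \eqref{Bcon}, \eqref{ind} and its initial condition. Moreover, $\curl B_n\times B_n\rightharpoonup\curl B\times B$ in $L^{6/5}(Q)$.

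Hence $f_n=\rho_ng+\mu^{-1}\curl B_n\times B_n$, which is bounded in $L^2L^1$, converges weakly to the corresponding force $f$. Finally, $\rho_n(t,X^i_n(t;x))=\rho_n(0,x)$ on $S_0^i$ by \cite[Lemma 3.2]{F}, valid for $\gamma>1$. Therefore
\begin{equation}\label{solid}
\rho_n\to\rho\quad\text{in }L^1_{\rm loc}(Q^s).
\end{equation}

\subsection{Continuity equation}

Let $T_k$ be smooth, concave and nondecreasing, equal to the identity on $[0,k]$ and constant on $[3k,\infty)$. By \eqref{ren}, $T_k(\rho_n)\to\overline{T_k}$ in $C_{\rm weak}([0,T];L^q)$ for all $q<\infty$. Hence $T_k(\rho_n)u_n\rightharpoonup\overline{T_k}u$. By \eqref{bd},
\begin{equation}\label{tail}
\|\rho_n-T_k(\rho_n)\|_{L^\infty L^1}+\|(\rho_n-T_k(\rho_n))u_n\|^2_{L^\infty L^1}\le Ck^{1-\gamma}.
\end{equation}
It follows that $\rho_nu_n\to\rho u$ weakly-$*$ in $L^\infty L^{2\gamma/(\gamma+1)}$. So the continuity equation holds in the limit, and $\rho|u|^2\in L^\infty L^1$ by convexity.

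\subsection{Convective term and pressure}

Let $\varphi\ge0$ be a cut-off supported in a cylinder $Q_1\Subset Q^f$. By Proposition \ref{key}, $\varphi\rho_nu_n$ is bounded in $L^2H^{-s}$ for some $s<1$. Its time derivative is bounded in $L^2H^{-3}$. Fix $q>\max\{3,\gamma\}$ with $s':=1-3/q>s$. The Aubin-Lions lemma gives
\begin{equation}\label{ms}
\varphi\rho_nu_n\to\varphi\rho u\quad\text{in }L^2H^{-s'}.
\end{equation}
If $w\in L^2H^1_{\rm loc}$ and $\varphi\rho|u||w|\in L^1$, then the duality pairing of $\varphi\rho u$ with $w$ is the Lebesgue integral, as one sees by truncating and mollifying $w$. The same holds for each $n$. Thus \eqref{ms} yields $\rho_nu_n\otimes u_n\to\rho u\otimes u$ in $\mathcal D'(Q^f)$.

Let $\mathcal A=\nabla\Delta^{-1}$ and $\mathcal R_{il}=\partial_l\mathcal A_i$. We use the commutator estimate \cite[Theorem 10.28]{FN}
\begin{equation}\label{com}
\|[w,\mathcal R_{il}]h\|_{H^{s'}}\le C\|w\|_{H^1}\|h\|_{L^q}.
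\end{equation}
Suppose that $h\in L^\infty$ and $G\in L^2$ vanish outside $Q$ and $\partial_th+\dv(hu_n)=G$. Omitting the index $n$, we claim
\begin{align}
-\int\varphi\big(ph-\T(u):\nabla\mathcal Ah\big)&=\int\big[\rho u\,\partial_t\varphi+(\rho u\otimes u+p\Id-\T(u))\nabla\varphi+\varphi f\big]\cdot\mathcal Ah\nonumber\\
&\quad+\big\langle\varphi\rho u_i,\,[u_l,\mathcal R_{il}]h+\mathcal A_iG\big\rangle.\label{test}
\end{align}
To see this, test \eqref{mom} with $\varphi\mathcal A(\omega_r*h)$. The commutator that appears is
\[
[u_l,\mathcal R_{il}](\omega_r*h)+\mathcal R_{il}[u_l,\omega_r*]h .
\]
It is bounded in $L^2H^{s'}$ by \eqref{com} and Friedrichs' lemma, so it converges weakly as $r\to0$. The remaining terms converge by dominated convergence or in $L^2$.

First take $h=(1+T_k(\rho_n))^{\gamma/q}-1$. Uniformly in $k$ and $n$, $h$ is bounded in $L^\infty L^q$ and $G$ in $L^2L^{2q/(q+2)}$. Hence $\mathcal Ah$ is bounded in $L^\infty$ and $\mathcal AG$ in $L^2H^{s'}_{\rm loc}$. Letting $k\to\infty$ in \eqref{test} we obtain
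\[
\int\varphi\,p_n\rho_n^{\gamma/q}\le C .
\]
Consequently $\alpha_n\rho_n^\beta\to0$ and $\rho_n^\gamma\rightharpoonup\overline{\rho^\gamma}$ in $L^1_{\rm loc}(Q^f)$. For $\phi\in T(S)$ the support of $\D(\phi)$ is compact in $Q^f$. So \eqref{mom} holds in the limit with the pressure $a\overline{\rho^\gamma}$.

Next compare \eqref{test} for $h_n=T_k(\rho_n)$ with the same identity for the limit equation and $h=\overline{T_k}$. The right-hand sides converge. Indeed, $\mathcal Ah_n\to\mathcal Ah$ locally uniformly. Moreover $h_n$ and $\mathcal R_{il}h_n$ converge strongly in $L^2H^{-1}_{\rm loc}$, so the commutators converge weakly in $L^2H^{s'}$ and can be paired with \eqref{ms}. On the left-hand side we use
\[
\int\varphi\,\T(u):\nabla\mathcal Ah=(2\nu+\lambda)\int\varphi h\dv u+2\nu\int u_i\,(h\,\partial_i\varphi-\partial_l\varphi\,\mathcal R_{il}h),
\]
where the last integral converges too. This proves the effective viscous flux identity
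\begin{equation}\label{flux}
a\big(\overline{\rho^\gamma T_k}-\overline{\rho^\gamma}\,\overline{T_k}\big)=(2\nu+\lambda)D_k\quad\text{in }Q^f,\qquad D_k:=\overline{T_k\dv u}-\overline{T_k}\dv u .
\end{equation}

\subsection{Strong convergence of the density}

We argue as in \cite{FNP}. Let $O_k$ be the weak limit of $|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}$. Since $z^\gamma$ is convex and $T_k$ is concave, the left-hand side of \eqref{flux} is at least $aO_k$. In $Q^s$ we have $O_k=D_k=0$ by \eqref{solid}. Hence $D_k\ge0$ and
\[
\int_QO_k\le C\int_QD_k\le C\limsup_n\|T_k(\rho_n)-\overline{T_k}\|_{L^2}\le C\Big(\int_QO_k\Big)^{\frac1{\gamma+1}}.
\]
So $\sup_k\int_QO_k<\infty$. As $\gamma+1>2$, this bound on the oscillation defect measure implies that the limit satisfies \eqref{ren}, see \cite[Lemma 3.8]{FN}. Each $T_k(\rho)$ is then a bounded solution of a transport equation with an $L^2$ source, and lies in $C([0,T];L^1)$ by \cite{DL}. By \eqref{tail} so does $\rho$.

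Renormalizing with $L_k(z)=z\int_1^zT_k(y)y^{-2}dy$ for each $n$ and in the limit gives
\[
\int_\Omega\big(\overline{L_k(\rho)}-L_k(\rho)\big)(t)=\int_0^t\!\!\int_\Omega\big(T_k(\rho)-\overline{T_k}\big)\dv u-D_k\le C\|T_k(\rho)-\overline{T_k}\|_{L^2}.
\]
The right-hand side tends to zero by interpolation between $L^1$ and $L^{\gamma+1}$. Thus $\overline{\rho\log\rho}=\rho\log\rho$. It follows that $\rho_n\to\rho$ in $L^1(Q)$ and $\overline{\rho^\gamma}=\rho^\gamma$ in $Q^f$.

\subsection{Proof of Theorems \ref{A} and \ref{B}}

For Theorem \ref{B} only the initial momentum remains. If $\phi\in\mathcal D(\Omega)$ is rigid near $\overline{S_0}$, then $\frac d{dt}\int\rho_nu_n\cdot\phi$ is bounded in $L^2(0,t_0)$ for some $t_0>0$ independent of $n$. So the initial value is preserved in the limit.

For Theorem \ref{A}, approximate the data in $L^\gamma\times L^1\times L^2$ by data admissible in Proposition \ref{app}, with convergence of the initial energies, as in \cite[Section 9]{S}. The energy inequality and Gronwall's lemma give \eqref{bd}. Theorem \ref{B} provides a weak solution, and \eqref{en} follows by lower semicontinuity.\qed

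\section{A system of particles}\label{s6}

From now on $1<\gamma<\frac98$. We first construct the building block of the iteration. It consists of a density perturbation $\eta$ and a momentum perturbation $q$, indexed by a large integer $n$.

\begin{proposition}\label{block}
There are constants $c_0,C_0>0$ depending only on $\gamma$, and for each large $n$ a number $\tau>0$, smooth functions $\eta,q$ with compact support in $(0,\tau)\times U$, and a function $e:(0,\tau)\to[0,C_0]$, such that
\[
\tau\to0,\qquad\partial_t\eta+\dv q=0,\qquad\int_0^\tau e\ge c_0\tau,
\]
and the following holds for every $L\ge1$. For smooth $\varrho\ge1/L$ with $\|\varrho\|_{C^1(\overline U)}\le L$ put
\[
v=\frac q{\varrho+\eta},\qquad \mathfrak f=\partial_tq+\dv(q\otimes v),\qquad W=|\eta|+|\eta|^\gamma+|v|+|\nabla v| .
\]
Then $\eta\ge-\varrho/2$ for large $n$ and, uniformly in $t$ and $\varrho$:
\begin{itemize}
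\item[(i)] $\|W\|_{L^1(U)}+\|q\|_{L^1(U)}+\|v\|_{H^1(U)}\to0$;
\item[(ii)] $\int q\,dy=0$, $\ \int\partial_tq\otimes y\,dy\to0$ and $\int q\otimes v\,dy-e\Id\to0$;
\item[(iii)] for large $n$ and all monotone $\psi$ on $\overline U$,
\[
\int\mathfrak f\cdot\psi\,dy-L\int W\dv\psi\,dy\ge-C_0\int_U\dv\psi\,dy .
\]
\end{itemize}
\end{proposition}

Fix an integer $K>210$ with $K(9-8\gamma)\ge150$, and put
\[
\ep=n^{-30},\qquad\tau=\ep^4,\qquad d_j=(100n)^{-j},\qquad\tau_j=\tau(3n^3)^{-j}\qquad(0\le j\le K).
\]
Constants in $\lesssim$ and $\approx$ may depend on $K$ and $L$, but not on $n$. Thus $\tau_j\approx\tau d_j^3$. Balls are denoted by $U(x,\ell)$.

\subsection{Cells}

A cell $c$ of level $j$ consists of a ball $U(x_c,d_j)$ and an open interval $I_c$ of length $\tau_j$. It is \emph{active} at the times $t\in I_c$. The only cell of level $0$ is given by $U$ and $(0,\tau)$.

A cell of level $j<K$ has $n^3$ children. Their balls are disjoint and lie in $U(x_c,d_j/32)$, and their intervals partition the middle third of $I_c$. So at most one cell of each level is active at a given time. We choose $\chi_c\in\mathcal D(I_c;[0,1])$, equal to $1$ on the middle half of $I_c$, by rescaling a fixed function.

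For a monotone $\psi$ and a fixed time we define
\[
A_j=d_j^{-3}\int_{U(x_c,d_j/16)}\dv\psi\ \ge0
\]
if the cell $c$ of level $j$ is active, and $A_j=0$ if no cell of that level is active.

\subsection{Particles}

A particle with mass $M$, centre $Y(t)$ and radius $r(t)$ has the density $\pi=M\omega_r(y-Y)$ and the velocity $V=\dot Y+(y-Y)\dot r/r$. It satisfies
\begin{equation}\label{part}
\partial_t\pi+\dv(\pi V)=0,\qquad\partial_t(\pi V)+\dv(\pi V\otimes V)=\pi\big(\ddot Y+(y-Y)\ddot r/r\big).
\end{equation}
An \emph{octahedron} of size $\ell(t)$ in the cell $c$ consists of six particles with the same $M$ and $r$ and with centres $x_c\pm\ell e_i$. We use two kinds.

\emph{Heavy particles.} For a cell $c$ of level $j\ge1$, rescale a fixed nonnegative bump so that it equals $1$ on $I_c$ and is supported in the concentric interval of triple length. Let $h_c$ be the sum of this bump and its reflection about the midpoint of the parent's interval. Let $\bar h$ be the mean of the $h_c$ over the $n^3$ siblings, so that $\bar h\le Cn^{-3}$. The cell $c$ carries an octahedron of size $d_j/4+\xi_c$, where
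\begin{equation}\label{xi}
M\ddot\xi_c=\Theta^{K+1-j}d_j^{-1}(h_c-\bar h),\qquad\xi_c(0)=\dot\xi_c(0)=0 .
\end{equation}
The absolute constant $\Theta$ is fixed below. The function $h_c-\bar h$ is even about the midpoint and has mean zero. Hence $\xi_c$ is supported in the middle half of the parent's interval, and
\begin{equation}\label{xib}
|\dot\xi_c|\lesssim\tau d_j^2/M,\qquad n^3M\dot\xi_c^2+|\xi_c|/d_j\lesssim n^3\tau^2d_j^4/M .
\end{equation}

\emph{Light particles.} A cell $c$ of level $K$ carries two further octahedra, with $M=\tau_K^2/d_K^2$ and sizes
\[
\ell_1=\frac{d_K}{64}\cos\theta,\qquad\ell_2=\frac{d_K}{64}\sin\theta,\qquad\theta=\frac{1+\chi_c'\tau_K/C_*}{4}\ \text{ compressed to the middle third of }I_c .
\]
Precisely, $\theta$ is obtained by rescaling to $I_c$ a fixed nonconstant smooth function with values in $[\frac18,\frac12]$ which equals $\frac14$ outside the middle third; any such function may be used. Put $e=2M(\dot\ell_1^2+\dot\ell_2^2)$ on $I_c$, and $e=0$ outside these intervals. Then $e\le C$ and $\int_0^\tau e=c\,3^{-K}\tau$.

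\emph{Masses and radii.} Write $d=d_j$ for a particle of level $j$. Each particle has a rest radius $r_0$ and a minimal radius $r_*$:
\[
\begin{array}{l|ccc}
&M&r_0&r_*\\\hline
\text{heavy, }j\le210\ \ (d\gtrsim\ep^7)&n^{-10}d^3&n^{-3}d&n^{-3}d\\
\text{heavy, }j>210\ \ (d\le\ep^7)&\ep^{10}d^3&\ep^3d&\ep^{13}d^2\\
\text{light}&\approx\ep^8d^4&\ep^3d&\ep^9d^4
\end{array}
\]
Let $c_0,\dots,c_j$ be the chain of cells leading to the cell of the particle. Put $j'=j-1$ for heavy and $j'=K$ for light particles, and set
\[
r(t)=r_0\,(r_*/r_0)^{(\chi_{c_0}(t)+\dots+\chi_{c_{j'}}(t))/(j'+1)} .
\]
Thus a particle contracts step by step as its ancestors become active, and its centre moves only while $r=r_*$.

Let $\pi^0$ be the density of a particle at $t=0$. Summing over all particles, we define
\[
\eta=\sum(\pi-\pi^0),\qquad q=\sum\pi V .
\]
These functions have compact support in $(0,\tau)\times U$ and solve $\partial_t\eta+\dv q=0$.

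\subsection{Small quantities}

For heavy particles, $n^3\tau^2d^4/M$ equals $n^{13}\tau^2d$ or $n^3d\ep^{-2}$. So by \eqref{xib}
\begin{equation}\label{sm1}
n^3M|\dot Y|^2+|\xi_c|/d\to0\qquad\text{for heavy particles.}
\end{equation}
In particular, the regions swept by different particles are disjoint. Since $\pi^0\lesssim1/n$, we have $\varrho-\pi^0\ge\varrho/2$, and on the support of a particle
\begin{equation}\label{vV}
v=\frac{\pi}{\varrho-\pi^0+\pi}\,V .
\end{equation}
The bound $|\nabla\omega|\le C\omega\log^2(C/\omega)$ gives $r|\nabla\pi|/(1+\pi)\lesssim\log^2n$. Hence
\begin{equation}\label{gradv}
|v|+|\nabla v|\lesssim\frac{|\dot Y|+|\dot r|}r\log^2n\quad\text{on }U(Y,r).
\end{equation}
At any time $O(n^3)$ centres are moving. In the first row of the table we have $|\dot Y|^2r_*\lesssim n^{17}\tau^2/d$. In the other two rows $|\dot Y|\lesssim\ep^{-6}d^{-1}$ and $|\dot Y|\lesssim M^{-1/2}$, respectively. In all cases
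\begin{equation}\label{sm2}
n^3|\dot Y|^2r\lesssim n^{20}\ep=n^{-10}.
\end{equation}

Fix a time and a particle. Let $k\le j'$ be the largest index for which $c_k$ is active, and put $s=d_k$. There are $\lesssim(s/d)^3$ particles with given $j$ and $k$, and
\begin{equation}\label{rdot}
|\dot r|\lesssim\frac{r\log n}{\tau s^3},\qquad|\ddot r|\lesssim\frac{r\log^2n}{\tau^2s^6}.
\end{equation}
For the particles whose radius varies we need four monomials in $r$ and $s$. Using $\gamma-1<\frac18$, one finds the following upper bounds, up to constants:
\[
\begin{array}{l|c|c|c}
&(r,s)=(r_0,1)&(r_*,d),\text{ heavy}&(r_*,d),\text{ light}\\\hline
m_1=(M/r^3)^\gamma r^2s^3/d^2&\ep^6&\ep^{-53/8}d^{13/8}&\ep^{-4}d^{9-8\gamma}\\
m_2=r^2/(\tau d^2)&\ep^2&\ep^2&\ep^2\\
m_3=Mr/(\tau^2d^2s^3)&\ep^5&\ep^{15}&\ep^9\\
m_4=r^3/(\tau^2d^3s^3)&\ep&\ep^{31}&\ep^{19}
\end{array}
\]
All entries are $\lesssim\ep$. For the upper right entry, which measures the pressure of the light particles, this follows from the choice of $K$. It is the place where $\gamma<\frac98$ is essential.

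With $\kappa=k/(j'+1)$, the radius $r$ equals $r_0^{1-\kappa}r_*^\kappa$ up to a factor $Cn^4$, and $s$ equals $d^\kappa$ up to a factor $Cn$. The exponents of $r$ and $s$ in the $m_i$ have modulus at most $3$. Therefore
\begin{equation}\label{sm3}
m_1+m_2+m_3+m_4\lesssim n^{15}\ep=n^{-15}\quad\text{at all times.}
\end{equation}

\subsection{Proof of Proposition \ref{block}}

Let $\psi$ be monotone. We use the quantities $\mathsf a$ and $\mathsf o$ of Lemma \ref{mono}.

\emph{Step 1: internal forces.} For a particle in the cell $c$, Lemma \ref{mono} gives
\[
\int_{U(Y,r)}\dv\psi\lesssim r^2\,\mathsf o(Y,r),\qquad\Big|\int\pi\frac{\ddot r}r(y-Y)\cdot\psi\Big|\le M|\ddot r|\,\mathsf o(Y,r),
\]
because the second integral vanishes for rigid $\psi$. It also gives
\[
\mathsf o(Y,r)\le\mathsf o(x_c,d/2)\lesssim d^{-2}\int_{U(x_c,d)}\dv\psi .
\]
For $k<j$ the balls $U(x_c,d)$ are disjoint and lie in the ball defining $A_k$. For $k=j$ the particle is light, and we use $\mathsf o(x_c,d/32)\lesssim dA_K$ instead. So the sum over the particles with given $j$ and $k$ satisfies
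\begin{equation}\label{sumo}
\sum\mathsf o(Y,r)\lesssim s^3d^{-2}A_k .
\end{equation}
The same bound holds for the rest balls $U(Y(0),r_0)$.

The function $|\eta|+|\eta|^\gamma$ is bounded by a multiple of $\sum\pi^\gamma$ plus the indicator functions of all these balls, and $\pi\lesssim1$ if $r$ is constant. Combine this with \eqref{gradv}, \eqref{rdot} and \eqref{sumo}. The resulting coefficient of $A_k$ is bounded by a multiple of
\[
\big(n^{-6}+m_1+m_2+m_3+n^3|\dot Y|rd\big)\log^3n,
\]
where the $m_i$ are absent if $r$ is constant. By \eqref{sm2} and \eqref{sm3},
\begin{equation}\label{err}
\int W\dv\psi+\sum\Big|\int\pi\frac{\ddot r}r(y-Y)\cdot\psi\Big|\le o(1)\sum_{k=0}^KA_k .
\end{equation}

\emph{Step 2: assertions (i) and (ii).} The choice $\psi=y$ in \eqref{err} gives $\|W\|_{L^1}\to0$. By \eqref{gradv}, $\|v\|_{H^1}^2\lesssim\max(n^3|\dot Y|^2r+m_4)\log^4n\to0$. Further, $\sum M(\dot r^2+r|\ddot r|)\lesssim\max m_3\log^2n\to0$.

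Together with \eqref{sm1}, this shows that only the translation of the light particles contributes to $\int q\otimes v$ in the limit. By \eqref{vV} that contribution is $e\Id+O(r_*^3|\dot Y|^2)=e\Id+o(1)$. The total mass of the particles tends to zero and their kinetic energy is bounded, so $\|q\|_{L^1}\to0$.

By symmetry, each octahedron contributes zero to $\int q$ and $(2M\ell\dot\ell+cMr\dot r)\Id$ to $\int q\otimes y$. For the light particles $\ell_1\dot\ell_1+\ell_2\dot\ell_2=0$. For the heavy ones, sums over siblings satisfy $\sum_c(h_c-\bar h)=0$ and $\sum_c|h_c-\bar h|\le C$. So \eqref{xi} and \eqref{sm1} give $\sum_cM(\ell\ddot\ell+\dot\ell^2)\to0$. This proves (i) and (ii).

\emph{Step 3: assertion (iii).} By \eqref{vV}, $q\otimes v\le\sum\pi V\otimes V$. Since $\D(\psi)\ge0$, \eqref{part} and \eqref{err} give
\begin{equation}\label{main}
\int\mathfrak f\cdot\psi-L\int W\dv\psi\ge\sum_{\text{octahedra}}M\ddot\ell\,\bar{\mathsf a}-o(1)\sum_kA_k,\qquad
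\bar{\mathsf a}:=\sum_{i,\pm}\pm(\omega_r*\psi_i)(x_c\pm\ell e_i).
\end{equation}
The functional $\bar{\mathsf a}$ vanishes on rigid fields. For the light octahedra we therefore have $|\bar{\mathsf a}|\le6\,\mathsf o(x_c,d/32)\le CdA_K$, while $M|\ddot\ell|\le C/d$. They contribute at least $-C_1A_K$.

Now let $c$ be a child of the active cell of level $j-1$, and put $o_c=\mathsf o(x_c,d/2)$. By Lemma \ref{mono},
\[
|\bar{\mathsf a}|\le6o_c,\qquad\sum_co_c\le Cn^3dA_{j-1}.
\]
Subtract a rigid field so that $|\psi|\le o_c$ on $U(x_c,d/2)$. For $y\in U(x_c\pm\ell e_i,r)$ and $y'=x_c\pm\frac d8e_i$, monotonicity gives
\[
0\le(\psi(y)-\psi(y'))\cdot(y-y')\le\pm\big(\ell-\tfrac d8\big)(\psi_i(y)-\psi_i(y'))+2r\,o_c .
\]
As $r\le n^{-3}d$, it follows that $\bar{\mathsf a}\ge\mathsf a(x_c,d/8)-Cn^{-3}o_c$. The first term on the right is nonnegative. If $c$ is active, it is at least $c_1dA_j$, and then $h_c\ge1$. Recalling that $\bar h\le Cn^{-3}$, we conclude
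\[
d^{-1}\sum_c(h_c-\bar h)\,\bar{\mathsf a}\ge c_1A_j-C_1A_{j-1},
\]
with absolute constants $c_1,C_1>0$.

Choose $\Theta=1+(C_1+1)/c_1$. By \eqref{xi}, the sum over the octahedra in \eqref{main} is at least
\[
\sum_{j=1}^K\Theta^{K+1-j}(c_1A_j-C_1A_{j-1})-C_1A_K\ge\sum_{j=1}^KA_j-C_1\Theta^KA_0 .
\]
This absorbs the errors with $k\ge1$ and proves (iii) for any $C_0\ge C_1\Theta^K+1$.\qed

\section{Iteration}\label{s7}

\subsection{Approximate solutions}

Fix an open ball $D\supset\overline\Omega$ centred at the origin. Let $\mathcal M$ be the set of all $\phi\in\mathcal D(D)$ for which $\tilde\phi=\phi+x$ is monotone. Restriction to lines shows that $|\phi|\le\operatorname{diam}D$ on $\mathcal M$. We measure a force $f\in L^1(D)$ by
\[
N(f)=\sup_{\phi\in\mathcal M}\Big(-\int f\cdot\phi\Big).
\]
This functional is nonnegative and Lipschitz on $L^1(D)$, and
\begin{equation}\label{Nb}
\Big|\int f\cdot\phi\Big|\le N(f)\,\|\D(\phi)\|_\infty\qquad\text{for all }\phi\in\mathcal D(D).
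\end{equation}

Let $\mathcal B$ be the space of all $B\in C([0,T];H^1(\Omega))$ with \eqref{Bcon} and $\nabla^2B\in L^2_{\rm loc}(Q^f)$. An \emph{approximate solution} consists of a smooth motion, a solution $B\in\mathcal B$ of \eqref{ind}, and a force $f\in C([0,T];L^1(D))$ such that \eqref{mom} holds with $f$ added to the forces.

\begin{proposition}\label{step}
There is $\kappa\in(0,1)$, depending only on $\gamma$, with the following property. For every approximate solution and every $\delta>0$ there is another one, denoted by primes, with the same $X$ and the same initial values of $\rho,u,B$, such that $w=u'-u$ satisfies, for all $t$,
\begin{gather}
\|\rho'-\rho\|_{L^\gamma}+\|\rho'w\|_{L^1}+\|w\|_{H^1}+\|B'-B\|_{H^1}\le\delta,\label{it1}\\
N(f')+\int\rho'|w|^2dx\le N(f)+\delta,\label{it2}\\
\int_0^TN(f')\,dt\le(1-\kappa)\int_0^TN(f)\,dt+\delta.\label{it3}
\end{gather}
\end{proposition}

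\pf
It suffices to obtain these bounds with $C(D,T)\delta$ in place of $\delta$.

\emph{Step 1: localization.} For $t_0\in[0,T]$ let $R$ be the tensor that Lemma \ref{stress} associates with $f(t_0)$. The boundaries of $\Omega$ and $S(t_0)$ are null sets. By Vitali's theorem we find finitely many disjoint ellipsoids
\[
E=x_0+2G\overline U\subset F(t_0),\qquad G=hR(x_0)^{1/2},\qquad\tfrac12R(x_0)\le R\le2R(x_0)\ \text{ on }E,
\]
and a function $\chi\in\mathcal D(S(t_0)\cup(D\setminus\overline\Omega);[0,1])$ such that
\begin{equation}\label{cov}
\sum_E\int_E\tr R+\int\chi\tr R\ge\frac12\int_D\tr R .
\end{equation}
These inclusions, and the bounds
\begin{equation}\label{fR}
\|f(t)+\dv R\|_{L^1}+\Big|N(f(t))-\int_D\tr R\Big|\le C\delta,
\end{equation}
persist for $t$ near $t_0$. We may thus split $[0,T]$ into finitely many intervals, on each of which $R$, $\chi$ and the ellipsoids are fixed. Let $I$ be one of them, and let $\vartheta\in\mathcal D(I;[0,1])$ equal $1$ on its middle half. We fill this middle half with consecutive intervals $(t_1,t_1+\tau)$, leaving a remainder shorter than $\tau$. From now on only $n$ varies.

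\emph{Step 2: the perturbation.} For each $E$ and $t_1$, let $\Phi(t,y)$ be the trajectory of $u$ with $\Phi(t_1,y)=x_0+Gy$. On $(t_1,t_1+\tau)\times\overline U$ we have $\nabla\Phi=G+O(\tau)$, $\nabla^2\Phi=O(\tau)$ and $\Phi\in E$. Apply Proposition \ref{block}, shifted in time, with
\[
\varrho(y)=\Lambda^{-1}\rho(t_1,x_0+Gy)\det G,\qquad\Lambda=\frac{\det G}{8C_0h^2}.
\]
Then $\rho\circ\Phi=\Lambda\varrho/\det\nabla\Phi$. Define
\[
\rho'\circ\Phi=\frac{\Lambda(\varrho+\eta)}{\det\nabla\Phi},\qquad w\circ\Phi=\nabla\Phi\,v,
\]
and $\rho'=\rho$, $w=0$ elsewhere. Since $\partial_t(\varrho+\eta)+\dv((\varrho+\eta)v)=0$, this is a smooth motion. By (i), the first three terms of \eqref{it1} tend to zero uniformly in $t$.

The support of $w$ lies in a fixed compact subset of $Q^f$, on which some $\varphi\in\mathcal D(Q^f)$ equals $1$. Hence
\[
\|w\times b\|_{L^2H^1}\le C\|w\|_{L^\infty H^1}\|\varphi b\|_{L^2H^2}.
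\]
With the operator $\mathcal L$ of Lemma \ref{lin}, the equation $b=\mathcal L(0,w\times(B+b))$ can therefore be solved by contraction, and $b\to0$ in $C([0,T];H^1)$. The field $B'=B+b\in\mathcal B$ solves \eqref{ind} for $u'$. The Lorentz force and $\rho g$ change by $o(1)$ in $C([0,T];L^1)$.

We may consequently take
\[
f'=f+f_1+\dv\Sigma+\vartheta\dv(\chi R)+o(1),
\]
where
\[
f_1=\rho'(\partial_t+u'\cdot\nabla)u'-\rho(\partial_t+u\cdot\nabla)u,\qquad\Sigma=a(\rho'^\gamma-\rho^\gamma)\Id-\T(w).
\]
The term $\vartheta\dv(\chi R)$ may be added because it annihilates $T(S)$.

\emph{Step 3: one ellipsoid.} Let $\phi\in\mathcal M$. All errors below are uniform in $\phi$ and $t$. The new acceleration at $\Phi(t,y)$ is $(\partial_t+v\cdot\nabla)(\partial_t\Phi+\nabla\Phi\,v)$. Therefore
\[
\int_Ef_1\cdot\phi=\Lambda\int\big(\eta\,\partial_t^2\Phi+2\nabla\partial_t\Phi\,q+\nabla^2\Phi(q,v)\big)\cdot\phi\circ\Phi+\Lambda\int\mathfrak f\cdot\nabla\Phi^T(\phi\circ\Phi).
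\]
The first integral on the right is $o(1)$ by (i) and (ii). In the second write $\nabla\Phi^T(\phi\circ\Phi)=\psi-\psi_0$, with
\[
\psi=\nabla\Phi^T(\tilde\phi\circ\Phi)+C\tau y,\qquad\psi_0=\nabla\Phi^T\Phi+C\tau y .
\]
Since $\tilde\phi$ is bounded, a suitable $C$ gives
\begin{equation}\label{pull}
0\le\D(\psi)-\nabla\Phi^T(\D(\tilde\phi)\circ\Phi)\nabla\Phi\le2C\tau\Id .
\end{equation}
In particular $\psi$ is monotone.

For any smooth $\psi_1$ the fields $\pm\psi_1+\|\nabla\psi_1\|_\infty y$ are monotone. So (ii) and (iii) imply $|\int\mathfrak f\cdot\psi_1|\le C\|\nabla\psi_1\|_\infty$. As $\psi_0\to Gx_0+G^2y$ in $C^1$, (ii) now gives
\begin{equation}\label{kin}
-\Lambda\int\mathfrak f\cdot\psi_0=\Lambda e\tr G^2+o(1)=\int_E\rho'|w|^2+o(1).
\end{equation}
Further, $|\Sigma\circ\Phi|\le CW$, and $|\D(\tilde\phi)\circ\Phi|\le C\dv\psi$ by \eqref{pull}. Thus
\[
\int_E\dv\Sigma\cdot\phi\ge-C\int W\dv\psi-o(1).
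\]
We apply (iii) with $L$ sufficiently large. For large $n$ we have $\nabla\Phi\nabla\Phi^T\le4h^2R\circ\Phi$ and $\det\nabla\Phi\ge\frac12\det G$. By \eqref{pull} and the choice of $\Lambda$,
\begin{align}
\int_E(f_1+\dv\Sigma)\cdot\phi&\ge\int_E\rho'|w|^2-\Lambda C_0\int_U\dv\psi-o(1)\nonumber\\
&\ge\int_E\rho'|w|^2-\int_ER:\D(\tilde\phi)-o(1).\label{one}
\end{align}

\emph{Step 4: summation.} By \eqref{fR}, $\int f\cdot\phi\ge\int R:\D(\tilde\phi)-N(f)-C\delta$. We add \eqref{one} for all $E$, and the contribution of $\vartheta\dv(\chi R)$. The terms containing $R:\D(\tilde\phi)\ge0$ have the total coefficient $1-\vartheta\chi-\sum1_E\ge0$ and can be dropped. For large $n$ this gives
\[
N(f')\le N(f)-\int\rho'|w|^2-\vartheta\int\chi\tr R+C\delta,
\]
which proves \eqref{it2}. Finally,
\[
\Lambda\tr G^2=\frac{\det G\,\tr R(x_0)}{8C_0}\ge\frac c{C_0}\int_E\tr R
\]
with an absolute $c>0$, and $e$ has mean at least $c_0$ on each period. Integration in time, with \eqref{kin}, \eqref{cov} and \eqref{fR}, yields \eqref{it3}.\qed

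\subsection{Proof of Theorem \ref{C}}

Start from the given motion, the field $\mathcal L(B_0,J/\sigma)$, and the residual of the momentum equation as the force. Apply Proposition \ref{step} repeatedly, with the tolerances
\[
\delta_k=2^{-k-2}\min\{\delta,1\}(1+\|u_k\|_\infty)^{-2},\qquad k=0,1,\dots
\]
By \eqref{it1}, $\rho_k$, $u_k$, $\rho_ku_k$ and $B_k$ converge, uniformly in time, in $L^\gamma$, $H^1$, $L^1$ and $H^1$, respectively. The limits $\rho,u$ lie within the required distance of $\bar\rho,\bar u$, and $B$ is bounded independently of $\delta$. With $w_k=u_{k+1}-u_k$ we also have
\[
\big\|\rho_{k+1}u_{k+1}\otimes u_{k+1}-\rho_ku_k\otimes u_k-\rho_{k+1}w_k\otimes w_k\big\|_{L^\infty L^1}\le C\delta_k .
\]
By \eqref{it2}, the quantity $\int\rho_k|u_k|^2dx+N(f_k)$ increases by at most $C\delta_k$ in each step, at every time. This bounds the kinetic energy independently of $\delta$.

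By \eqref{it3}, $\sum_k\int_0^TN(f_k)\,dt<\infty$. Using \eqref{it2} again, we see that $\rho_ku_k\otimes u_k$ is a Cauchy sequence in $L^1(Q)$. Its limit is $\rho u\otimes u$, since a subsequence of $(\rho_k,u_k)$ converges almost everywhere. By \eqref{Nb}, $f_k\to0$ in the sense of distributions, so \eqref{mom} holds.

The equations \eqref{ren} and \eqref{ind}, the compatibility and the initial conditions hold for every $k$, and they pass to the limit.\qed

\section{Appendix}

For a vector field $\psi$ define
\[
\mathsf a(x,\ell)=\sum_{i=1}^3\big(\psi_i(x+\ell e_i)-\psi_i(x-\ell e_i)\big),\qquad
\mathsf o(x,\ell)=\min_{\psi'\text{ rigid}}\ \sup_{U(x,\ell)}|\psi-\psi'| .
\]

\begin{lemma}\label{mono}
If $\psi$ is monotone on $\overline{U(x,\ell)}$, then, with absolute constants,
\[
\mathsf o(x,\ell/2)\le C\,\mathsf a(x,\ell),\qquad c\,\mathsf o(x,\ell/2)\le\ell^{-2}\int_{U(x,\ell)}\dv\psi\le C\,\mathsf o(x,\ell).
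\]
\end{lemma}

\pf
Let $x=0$ and $\ell=1$. For $P,P'\in\{\pm e_i\}$, the numbers $(\psi(P)-\psi(P'))\cdot(P-P')$ are nonnegative and add up to $12\mathsf a$. They depend linearly on the six values $\psi(P)$, and they all vanish only if these values come from a rigid field. After subtracting a rigid field we thus have $|\psi(P)|\le C\mathsf a$.

For $|y|\le\frac12$ choose $P$ with $\psi(y)\cdot P\ge|\psi(y)|/\sqrt3$. Then
\[
\big(\tfrac1{\sqrt3}-\tfrac12\big)|\psi(y)|\le\psi(y)\cdot(P-y)\le\psi(P)\cdot(P-y)\le C\mathsf a .
\]
This is the first inequality. The second follows by averaging it over all orthonormal frames and applying the divergence theorem, which also gives the third.\qed

The next lemma is a variant of the description of the polar cone of monotone maps in \cite{CW}.

\begin{lemma}\label{stress}
For $f\in L^1(D)$ and $\delta>0$ there is a smooth, symmetric, positive definite tensor $R$ on $\overline D$ with
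\[
\|f+\dv R\|_{L^1(D)}+\Big|N(f)-\int_D\tr R\Big|\le\delta .
\]
\end{lemma}

\pf
On continuous symmetric tensor fields $A$ on $\overline D$, consider the sublinear functional $N(f)\max_x(\lambda_{\max}A(x))_+$. It dominates the linear functional $-\D(\phi)\mapsto-\int f\cdot\phi$, $\phi\in\mathcal D(D)$. The Hahn-Banach theorem gives a tensor-valued measure $R_0$ with $\dv R_0=-f$ in $D$. Testing with $A\le0$ and with $A=\Id$ shows that $R_0\ge0$ and $\tr R_0(\overline D)\le N(f)$.

Set $R(x)=(\omega_r*R_0)(\kappa x)+r\Id$, with $\kappa<1$ close to $1$ and then $r$ small. Then $f+\dv R$ is small in $L^1(D)$, and $\int_D\tr R$ exceeds $N(f)$ by an arbitrarily small amount at most. The reverse bound follows from $N(-\dv R)\le\int_D\tr R$.\qed

\begin{lemma}\label{lin}
Let a smooth motion be given, let $B_0$ be as in Theorem \ref{C}, and let $Z\in L^2H^1_0$. Then \eqref{ind}, with $Z$ in place of $J/\sigma$, has a solution $B=\mathcal L(B_0,Z)\in\mathcal B$ with $B(0)=B_0$. The map $\mathcal L$ is linear and, for $\varphi\in\mathcal D(Q^f)$,
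\[
\|B\|_{C([0,T];H^1)}+\|\varphi B\|_{L^2H^2}\le C_\varphi\big(\|B_0\|_{H^1}+\|Z\|_{L^2H^1}\big).
\]
\end{lemma}

\pf
Let $\Phi$ be the flow of $u$. Put $H=\nabla\Phi^T(B\circ\Phi)$, $\tilde Z=\nabla\Phi^T(Z\circ\Phi)$ and $\Gamma=\det\nabla\Phi\,(\nabla\Phi^T\nabla\Phi)^{-1}$. For divergence-free $B$, the equation follows from
\[
\int\partial_t(\Gamma H)\cdot b+\frac1{\sigma\mu}\int\Gamma^{-1}\curl H\cdot\curl b=\int\curl\tilde Z\cdot b\qquad\text{for all }b\in\mathcal V,
\]
where $\mathcal V=\{b\in H(\curl;\Omega):\curl b=0\text{ in }S_0\}$ does not depend on time.

The principal form is symmetric and Lipschitz in $t$, and $\Gamma$ is smooth and uniformly positive definite. For such problems, with the initial value in $\mathcal V$ and the source in $L^2(Q)$, maximal regularity \cite{ADLO} gives a unique solution $H\in H^1(0,T;L^2)\cap C([0,T];\mathcal V)$, which depends boundedly on the data.

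Testing with gradients shows that $\dv B=0$ and $B\cdot\mathrm n=0$. The div-curl estimate then gives $B\in C([0,T];H^1)$, and hence $\partial_tB\in L^2(Q)$. In $Q^f$ we have $-\Delta B=\sigma\mu(\curl(u\times B+Z)-\partial_tB)\in L^2$, and interior elliptic regularity completes the proof.\qed

\end{document}
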